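# Principal specializations of Schubert and Grothendieck polynomials: pattern positivity and Stanley's limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the principal specialization of every $\beta$-Grothendieck polynomial is a nonnegative combination of permutation pattern counts. This settles conjectures of Gao, Mészáros–Tanjaya, Dennin and Bai–Gu–Guo–Liu. We also prove that $n^{-2}\log\max_{w\in S_n}\mathfrak S_w(1,\dots,1)$ converges, answering the existence part of a question of Stanley.

## 1. Introduction

Let $\partial_i$ be the divided difference operator, and put $\bar\partial_i f=\partial_i((1+\beta x_{i+1})f)$. The $\beta$-Grothendieck polynomials are defined by $\mathfrak G_{w_0}=x_1^{n-1}\cdots x_{n-1}$ and $\mathfrak G_{ws_i}=\bar\partial_i\mathfrak G_w$ when $w_i>w_{i+1}$. At $\beta=0$ they are the Schubert polynomials $\mathfrak S_w$. Write $\Upsilon_w(\beta)=\mathfrak G_w(1,\dots,1)$, with value $1$ for the empty permutation.

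For $w\in S_n$ and $I\subseteq[n]$, let $w|I$ be the pattern of $w$ in positions $I$. Define
$$c_w(\beta)=\sum_{I\subseteq[n]}(-1)^{n-|I|}\Upsilon_{w|I}(\beta).$$
If $p_v(w)$ counts occurrences of the pattern $v$ in $w$, Möbius inversion gives
$$\Upsilon_w(\beta)=\sum_{I\subseteq[n]}c_{w|I}(\beta)=\sum_v c_v(\beta)\,p_v(w).\tag{1}$$

**Theorem 1.** For every $w\in S_n$ we have $c_w(\beta)\in\mathbb Z_{\ge0}[\beta]$. More generally, for every $J\subseteq[n]$,
$$\sum_{J\subseteq I\subseteq[n]}(-1)^{n-|I|}\Upsilon_{w|I}(\beta)\in\mathbb Z_{\ge0}[\beta].\tag{2}$$

The inequality $c_w(0)\ge0$ was conjectured by Gao [Ga] and independently by Gaetz. Its extension to $c_w(\beta)$ was conjectured by Dennin [De]. Statement (2) was conjectured by Mészáros and Tanjaya [MT] for $\beta=0$, and by Bai, Gu, Guo and Liu [BGGL] in general.

Lower bounds involving particular patterns were proved in [We, Ga, GL]. Apart from computer checks for $n\le9$, the conjectures were known in the following cases.

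| Patterns avoided by $w$ | Result | Source |
|---|---|---|
| 1432 and 1423 | (2) at $\beta=0$ | [MT] |
| 1243 | $c_w(0)\ge0$ | [De] |
| 1243 and 2143 | $c_w(\beta)\in\mathbb Z_{\ge0}[\beta]$ | [De] |
| 1423 | (2) | [BGGL] |
| 1342 | $c_w(\beta)\in\mathbb Z_{\ge0}[\beta]$ | [BGGL] |

Our second result concerns the size of these numbers. Let $u(n)=\max_{w\in S_n}\Upsilon_w(0)$. Stanley [St] asked whether $n^{-2}\log_2u(n)$ converges, and to what value. Morales, Pak and Panova [MPP] proved convergence, to about $0.293$, when the maximum is restricted to layered permutations. Counting alternating sign matrices bounds the unrestricted upper limit by $0.38$. Existence of the limit is listed as open by Anderson, Panova and Petrov [APP], who also showed that maximizers need not be layered.

**Theorem 2.** The limit $\gamma=\lim_{n\to\infty}n^{-2}\log_2u(n)$ exists.

We do not determine $\gamma$. By (1) and Theorem 1, the largest $c_v(0)$ over patterns of size at most $n$ lies between $2^{-n}u(n)$ and $u(n)$. It is therefore also $2^{(\gamma+o(1))n^2}$.

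**Method.** The number $\Upsilon_w(0)$ is the dimension of a flagged Weyl module [KP], which is spanned by products of minors of a triangular matrix. Fan and Guo [FG] separated these products according to the matrix entries they involve. They proved that the products are linearly independent exactly when $w$ avoids 1432 and 1423. The proof in [MT] is inclusion–exclusion on that basis.

We use the same separation by matrix entries, without needing independence. Once column $a$ of the matrix is set equal to the coordinate vector $e_a$, deleting position $a$ from $w$ amounts to keeping the part of the module that involves no entry of row $a$ (Lemma 6). Koszul complexes account for the remaining terms.

We work on Bott–Samelson varieties, following Magyar [Ma]. Obtaining a sign from homology concentrated in one degree is in the spirit of Brion [Br]. The proof of Theorem 2, in Section 6, is combinatorial and independent of the rest.

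All varieties are over $\mathbb C$. A sheaf is *acyclic* if its higher cohomology vanishes. For a vector bundle $\mathcal E$, put $\lambda_t(\mathcal E)=\sum_m t^m[\Lambda^m\mathcal E]$.

## 2. A vanishing lemma

Fix a vector space $V$ with a complete flag. A *Bott–Samelson tower* $X_r\to\cdots\to X_0=\mathrm{pt}$ is built as follows. Each step is the $\mathbb P^1$-bundle that replaces one proper nonzero member $F'$ of the current flag by any subspace $F$ of the same dimension between its neighbours $F_-\subset F_+$.

Let $\Theta_r$ be the product, over all steps, of the line bundles $(F_+/F)^{-1}$. A *quotient word* is a tensor product of bundles $V/G$, where each $G$ is a member of a flag occurring at some stage. Repetitions and the empty product are allowed.

**Lemma 3.** For every quotient word $T$, the bundle $\Theta_r\otimes T$ is acyclic on $X_r$.

*Proof.* Induct on $r$, the case $r=0$ being trivial. Let $F_-,F,F',F_+$ refer to the last step, and induct also on the number of factors $V/F$ in $T$.

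If there are none, then $\Theta_r\otimes T$ is a pullback from $X_{r-1}$ tensored with a line bundle of fibre degree $-1$. All its cohomology vanishes.

Otherwise write $T=(V/F)\otimes T'$ and $\mathcal N=\Theta_r\otimes T'$. The natural map $F/F_-\to F_+/F'$ vanishes simply along the section $D=\{F=F'\}\cong X_{r-1}$. Tensor the following exact sequences with $\mathcal N$:
$$0\to F_+/F'\to V/F'\to V/F_+\to0,$$
$$0\to F/F_-\to F_+/F'\to(F_+/F')|_D\to0,$$
$$0\to F/F_-\to V/F_-\to V/F\to0.$$
By the inner induction, the products of $\mathcal N$ with $V/F'$, $V/F_+$ and $V/F_-$ are acyclic. By the outer induction, so is
$$(\mathcal N\otimes F_+/F')|_D=\Theta_{r-1}\otimes T'|_D.$$

The first sequence gives $H^k(\mathcal N\otimes F_+/F')=0$ for $k\ge2$. The second then gives $H^k(\mathcal N\otimes F/F_-)=0$ for $k\ge2$. The third gives $H^k(\mathcal N\otimes V/F)=0$ for $k\ge1$. ∎

## 3. A variety for each pattern

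Fix $w\in S_n$. For $I\subseteq[n]$, $0\le p\le n$ and $1\le q\le n+1$, put
$$I(p,q)=\{i\in I: i\le p,\ w_i\ge q\}.$$
Let $Z_I$ be the variety of arrays $(F_{p,q})$ of subspaces of $\mathbb C^n$ such that
$$\dim F_{p,q}=|I(p,q)|,\qquad F_{p-1,q}\subseteq F_{p,q}\supseteq F_{p,q+1},\qquad F_{p,1}=\langle e_i:i\in I,\ i\le p\rangle.$$
For $p\in I$, define bundles
$$L_p=\det F_{p-1,w_p}^{\,*},\qquad Q_p=F_{p,1}/F_{p,w_p},$$
and let $\sigma_p$ be the section of $Q_p$ given by $e_p$.

Removing repeated rows and columns of the array identifies these data with the corresponding data for the permutation $w|I$ and its full set of positions.

**Proposition 4.** The variety $Z_I$ is a Bott–Samelson tower. Moreover:

(a) The bundle $\bigotimes_{p\in I}L_p^{k_p}\otimes\Lambda^{m_p}Q_p^*$ is acyclic for all $k_p,m_p\ge0$.

(b) $\Upsilon_{w|I}(\beta)=\chi\bigl(Z_I,\ \prod_{p\in I}L_p\,\lambda_\beta(Q_p^*)\bigr)$.

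*Proof.* We may assume $I=[n]$. Row $p$ of the array is a complete flag of $\mathbb C^p$. Extend it by $\mathbb C^{p+1},\dots,\mathbb C^n$ to a flag $F^p_\bullet$ of $V=\mathbb C^n$, indexed by dimension.

Put $d=|I(p-1,w_p)|$. The conditions relating rows $p-1$ and $p$ are
$$F^p_i=F^{p-1}_i\quad(i\le d),\qquad F^{p-1}_{i-1}\subset F^p_i\quad(d<i\le p).$$
Thus row $p$ is obtained by replacing the members of dimensions $p-1,p-2,\dots,d+1$, in that order. This describes $Z_I$ as a tower, with $\Theta=\bigotimes_p(\det Q_p)^{-1}$.

(a) For $m\le\operatorname{rk}Q_p$ we have
$$\Lambda^mQ_p^*\cong(\det Q_p)^{-1}\otimes\Lambda^{\operatorname{rk}Q_p-m}Q_p.$$
The bundle $Q_p$ is a direct summand of $V/F_{p,w_p}$, and $L_p\cong\det(V/F_{p-1,w_p})$. Exterior powers are summands of tensor powers. So the bundle in (a) is a summand of $\Theta\otimes T$ for a quotient word $T$, and Lemma 3 applies.

(b) Let $x_i$ denote the K-class of $(F_i/F_{i-1})^*$ in the current flag. Pushforward along a step replacing $F_i$ acts on polynomials in these classes by the Demazure operator $f\mapsto\partial_i(x_if)$. In the flag $F^p_\bullet$,
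$$L_p=x_1\cdots x_d,\qquad \lambda_\beta(Q_p^*)=\prod_{i=d+2}^p(1+\beta x_i).$$
Put $\bar\pi_if=\bar\partial_i(x_if)$. Multiplying by these two classes and pushing forward through row $p$ is the operator
$$\Phi_p=x_1\cdots x_d\,\bar\pi_{p-1}\cdots\bar\pi_{d+1}.$$
Hence the Euler characteristic is $\Phi_1\cdots\Phi_n(1)$ evaluated at $x_1=\dots=x_n=1$.

If $\mu_i=\mu_{i+1}+1$, then $\bar\partial_i(x^\mu f)=x^\mu x_i^{-1}\bar\pi_if$. With $\delta_p=\prod_{i\le p}x_i^{p-i}$, repeated use of this identity gives
$$\bar\partial_{p-1}\cdots\bar\partial_{d+1}(\delta_pf)=\delta_{p-1}\Phi_pf.$$
Let $w^{(p)}$ be $w$ with its first $p$ entries sorted decreasingly. Then $\bar\partial_{p-1}\cdots\bar\partial_{d+1}$ sends $\mathfrak G_{w^{(p)}}$ to $\mathfrak G_{w^{(p-1)}}$. Starting from $\mathfrak G_{w^{(n)}}=\delta_n$, we obtain $\mathfrak G_w=\Phi_1\cdots\Phi_n(1)$. ∎

Related operator formulas appear in [Ma, MSS]. A similar grouping of factors into bundles is used for Chern classes in [NW].

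## 4. Minors and deletion of a position

Let $p\in I$, and fix the rows before $p$. The choices of row $p$ with $F_{p,w_p}\not\subseteq F_{p-1,1}$ correspond to vectors $v\in F_{p-1,1}/F_{p-1,w_p}$, through
$$F_{p,q}=F_{p-1,q}+\langle e_p+v\rangle\qquad(q\le w_p).\tag{3}$$
The section $\sigma_p$ can vanish only in this chart, where it equals $-v$. Its zero scheme therefore selects one reduced point in each fibre of row $p$.

For $C\subseteq I$, it follows that
$$Y_{I,C}=\{\sigma_a=0\text{ for all }a\in I\setminus C\}\subseteq Z_I$$
is smooth, irreducible and projective, of codimension $\sum_{a\in I\setminus C}\operatorname{rk}Q_a$. Its structure sheaf is resolved by the Koszul complex of these sections.

Fix $C$, and abbreviate $Y_I=Y_{I,C}$. Fix also integers $k_p,m_p\ge0$ for $p\in C$, and put
$$\mathcal B_I=\bigotimes_{p\in C}L_p^{k_p}\otimes\Lambda^{m_p}Q_p^*\ \text{ on }Y_I,\qquad M_I=H^0(Y_I,\mathcal B_I).$$

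**Lemma 5.** The bundle $\mathcal B_I$ is acyclic.

*Proof.* The Koszul complex gives a finite left resolution of $\mathcal B_I$ on $Z_I$ by direct sums of the bundles in Proposition 4(a). ∎

### Coordinates

Let $U_I\subseteq Y_I$ be the dense open set where (3) applies for every $p\in I$. It is the affine space of unitriangular $I\times I$ matrices $y$ whose off-diagonal entries vanish except for
$$y_{ip}\quad\text{with}\quad i<p,\quad w_i<w_p,\quad p\in C.\tag{4}$$
The space $F_{p,q}$ is spanned by the columns indexed by $I(p,q)$. Indeed, by induction and triangularity, the $e_i$ with $i\in I$, $i<p$ and $w_i<w_p$ form a basis of $F_{p-1,1}/F_{p-1,w_p}$. The $y_{ip}$ are the coordinates of $v$ in this basis.

The same vectors $e_i$ frame $Q_p$ on $U_I$. Let $\theta_{ip}$ be the dual frame. Trivialize $L_p$ by the Plücker coordinate indexed by $D_p=I(p-1,w_p)$, which is a column of the Rothe diagram of the pattern. The Plücker coordinate indexed by $R$ then becomes the minor $\det y^R_{D_p}$, as in the flagged Weyl module.

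These choices embed every $M_I$ in the single algebra $\mathbb C[y_{ip}]\otimes\Lambda[\theta_{ip}]$, with indices as in (4). For $a\notin C$, define the *$a$-degree* of a monomial to be its total degree in the variables $y_{ap}$ and $\theta_{ap}$. Let $\rho_a$ set these variables to zero.

**Lemma 6.** Let $a\in I\setminus C$ and $I'=I\setminus\{a\}$. Then $M_I$ is graded by $a$-degree, and its part of degree zero is $M_{I'}$.

*Proof.* Embed $Y_{I'}$ in $Y_I$ by adding $\langle e_a\rangle$ to $F_{p,q}$ whenever $p\ge a$ and $q\le w_a$. In $U_I$, the image is defined by the vanishing of all $y_{ap}$.

Under this embedding $L_p$ restricts to $L_p$. We choose the sign of the identification to match the trivializations. The bundle $Q_p$ restricts to $Q_p\oplus\langle e_a\rangle$ if $a<p$ and $w_a<w_p$, and to $Q_p$ otherwise. Discarding the summands involving $e_a^*$ gives a map $\mathcal B_I|_{Y_{I'}}\to\mathcal B_{I'}$. On sections it is $\rho_a$, so $\rho_a(M_I)\subseteq M_{I'}$.

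Let $t\in\mathbb C^*$ scale $e_a$ by $t^{-1}$ and fix the other $e_i$. This action preserves $Y_I$. Linearize each $L_p$ so that its trivializing section is invariant. Since $a\notin C$, column $a$ of $y$ is $e_a$. Hence $y_{ap}$ and $\theta_{ap}$ have weight $1$, and all other variables have weight $0$. Thus $M_I$ is graded by $a$-degree, and
$$(M_I)_0=\rho_a(M_I)\subseteq M_{I'}.$$

It remains to compare dimensions. We make two observations.

First, $\mathcal B_I$ has nonnegative weights at every fixed point. For $Q_p^*$, this holds because it is a subbundle of $F_{p,1}^*$. The bundle $L_p$ is generated by Plücker coordinates. These are weight vectors, and the nonzero ones have nonnegative weight because they are polynomials in $y$.

Second, $Y_{I'}$ is a component of the fixed locus: it is closed, irreducible and fixed, and it contains all fixed points of $U_I$. Its conormal weights are positive. Every other fixed component has a negative conormal weight. Otherwise its Białynicki-Birula cell [BB], defined using $\lim_{t\to0}t^{-1}z$, would be open and would meet $U_I$. But all points of $U_I$ have their limit in $Y_{I'}$.

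By Lemma 5 and the holomorphic Lefschetz formula [AS],
$$\sum_j t^j\dim(M_I)_j=\sum_P\chi_t\!\left(P,\ \frac{\mathcal B_I|_P}{\lambda_{-1}(N_P^*)}\right).$$
Here $P$ runs over the fixed components, $N_P^*$ is the conormal bundle, and $\chi_t$ is the equivariant Euler characteristic. Split $N_P^*=N_+\oplus N_-$ by the sign of the weights. The expansion of $1/\lambda_{-1}(N_P^*)$ at $t=0$ is
$$(-1)^{\operatorname{rk}N_-}\operatorname{Sym}(N_+)\otimes\operatorname{Sym}(N_-^*)\otimes\det N_-^*.$$
By the two observations, only $P=Y_{I'}$ contributes a constant term. The weight-zero part of $\mathcal B_I|_{Y_{I'}}$ is $\mathcal B_{I'}$. Therefore
$$\dim(M_I)_0=\chi(Y_{I'},\mathcal B_{I'})=\dim M_{I'}.\qquad∎$$

## 5. Proof of Theorem 1

Write $L_p\lambda_\beta(Q_p^*)=\lambda_{-1}(Q_p^*)+R_p$, where
$$R_p=\bigl(1-\lambda_{-1}(Q_p^*)\bigr)+(L_p-1)+\sum_{m\ge1}\beta^m\,[L_p\otimes\Lambda^mQ_p^*].\tag{5}$$
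Expand the product in Proposition 4(b). The Koszul resolution of $Y_{I,C}$ gives
$$\Upsilon_{w|I}(\beta)=\sum_{C\subseteq I}\chi\Bigl(Y_{I,C},\prod_{p\in C}R_p\Bigr).$$
Consequently
$$c_w(\beta)=\sum_{C\subseteq[n]}\ \sum_{C\subseteq I\subseteq[n]}(-1)^{n-|I|}\chi\Bigl(Y_{I,C},\prod_{p\in C}R_p\Bigr).\tag{6}$$

Fix $C$. Up to a power of $\beta$, each summand of (5) is the class of one of the following complexes. In each, the rightmost term has homological degree $0$.

1. $\cdots\to\Lambda^3Q_p^*\to\Lambda^2Q_p^*\to Q_p^*$, with differential given by contraction with $\sigma_p$.
2. $\mathcal O\xrightarrow{\,s_p\,}L_p$.
3. The single bundle $L_p\otimes\Lambda^mQ_p^*$.

Here $s_p$ is a general linear combination of Plücker coordinates. We choose it on $Y_{[n]}$ and restrict it to each $Y_I$ using the embeddings from Lemma 6.

Choose one of these complexes for each $p\in C$, independently of $I$. Let $\mathcal K_I$ be their tensor product on $Y_I$, and let $K_I$ be its complex of global sections. Every term of $\mathcal K_I$ is a direct sum of bundles of the form $\mathcal B_I$. By Lemma 5 and (6), it suffices to prove
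$$\sum_{C\subseteq I\subseteq[n]}(-1)^{n-|I|}\chi(K_I)\ge0.\tag{7}$$

**Step 1: $K_I$ has homology only in degree zero.** We first show this for $\mathcal K_I$ at a point $z\in Y_I$.

A factor of type 1 with $\sigma_p(z)\ne0$ is locally homotopy equivalent to $\mathcal O$. A factor of type 2 with $s_p(z)\ne0$ is locally contractible. A factor of type 3 is locally free. So we need only consider factors whose sections vanish at $z$.

The relevant $\sigma_p$ cut out, transversally, a smooth variety $Y_{I,C'}$ with $C'\subseteq C$. The Plücker coordinates generate $L_p$. By Bertini's theorem, we can therefore choose the $s_p$ so that every subfamily cuts each of the finitely many $Y_{I,C'}$ transversally.

The components of all the sections that vanish at $z$ then form part of a regular system of parameters. The tensor product of the corresponding factors is thus a flat base change of a tensor product, over $\mathbb C$, of Koszul complexes and truncated Koszul complexes in disjoint sets of variables. Each of those has homology only in degree zero. By the Künneth formula, so does their product.

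Hence $\mathcal K_I$ is a bounded complex of acyclic sheaves that is exact in positive degrees. Splitting it into short exact sequences, starting from the left, shows that $K_I$ is exact in positive degrees too.

**Step 2: inclusion–exclusion.** The substitutions $\rho_a$ commute with the differentials. Indeed, up to sign these are built from multiplication by $s_p$ and from $\sum_i y_{ip}\,\partial/\partial\theta_{ip}$.

For $S\subseteq I\setminus C$, let $K_{I,S}\subseteq K_I$ be the subcomplex killed by all $\rho_a$ with $a\in S$. By Lemma 6, each term of $K_I$ is multigraded by the $a$-degrees for $a\in I\setminus C$, although the differentials need not preserve these gradings. The corresponding term of $K_{I,S}$ is the part having positive $a$-degree for every $a\in S$.

For $a\in I\setminus(C\cup S)$, Lemma 6 therefore gives an exact sequence of complexes
$$0\to K_{I,S\cup\{a\}}\to K_{I,S}\xrightarrow{\ \rho_a\ }K_{I\setminus\{a\},S}\to0.\tag{8}$$
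Its homology sequence contains
$$H_{j+1}(K_{I\setminus\{a\},S})\to H_j(K_{I,S\cup\{a\}})\to H_j(K_{I,S}).$$
By Step 1 and induction on $|S|$, we get $H_j(K_{I,S})=0$ for all $j>0$. There are no terms in negative degrees. Additivity of Euler characteristics in (8) now yields
$$\sum_{C\subseteq I\subseteq[n]}(-1)^{n-|I|}\chi(K_I)=\chi\bigl(K_{[n],[n]\setminus C}\bigr)=\dim H_0\bigl(K_{[n],[n]\setminus C}\bigr)\ge0.$$
This proves (7), so $c_w(\beta)\in\mathbb Z_{\ge0}[\beta]$.

Finally, substituting (1) into the sum in (2) gives $\sum_{A\supseteq[n]\setminus J}c_{w|A}(\beta)$. This proves (2). ∎

## 6. Proof of Theorem 2

We subdivide pipe dreams into nearly homogeneous blocks and then replicate the blocks independently. The subdivision uses the standard energy-increment argument. The replication is inspired by the variational principle for domino tilings [CKP].

A *chain* in $\mathbb Z^2$ is a sequence that increases strictly in both coordinates. Let $\operatorname{len}_E(R)$ be the largest size of a chain in $E\cap R$. For $z\le z'$, let $(z,z']$ be the half-open rectangle with these corners.

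Put $r_w(p,q)=\#\{i\le p:w_i\le q\}$. Let $\Delta_w$ be the simplicial complex of sets $E\subseteq[n]^2$ satisfying
$$\operatorname{len}_E\bigl((n-p,n]\times(0,q]\bigr)\le r_w(p,q)\qquad(p,q\in[n]).$$
After reversing the rows, this is the antidiagonal complex of Knutson and Miller. By [KM, Theorem B], its facets are the complements of the reduced pipe dreams of $w$. We use only the following consequence, in which $\ell(w)$ is the number of inversions:

> $\Delta_w$ has exactly $\Upsilon_w(0)$ facets, and each has $n^2-\ell(w)$ elements.

Fix an integer $b\ge400$ and put $H=2b^6$. Let $n$ be a positive multiple of $b^{H+6}$, and choose $w\in S_n$ with $\Upsilon_w(0)=u(n)$. A *scale* is one of the $H$ numbers $b^6,\dots,b^{H+5}$. An *$m$-block* is a square of the grid of mesh $m$ in $(0,n]^2$.

### Step 1: choosing a scale

Let $E$ be a facet. For $s\in\{0,n/b,\dots,n-n/b\}$, define at lattice points
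$$f_s(x,y)=\operatorname{len}_E\bigl((s,x]\times(0,y]\bigr),$$
with value $0$ when $x\le s$. Interpolate bilinearly on unit squares. Both partial derivatives lie in $[0,1]$. Concatenating chains shows that, for lattice points $(s,0)\le z\le z'$,
$$\operatorname{len}_E((z,z'])\le f_s(z')-f_s(z).\tag{9}$$

Let $g_{s,m}$ be obtained by averaging $\nabla f_s$ on each $m$-block. For fixed $s$, the differences $g_{s,m/b}-g_{s,m}$ are orthogonal in $L^2$ of normalized area. Their squared norms sum to at most $\|\nabla f_s\|^2\le2$. We can therefore choose a scale $m=m(E)$ such that, with $\mu=m/b$,
$$\sum_s\|g_{s,\mu}-g_{s,m}\|^2\le 2b/H=b^{-5}.$$

Call an $m$-block *bad* if $|g_{s,\mu}-g_{s,m}|>1/b$ somewhere on it for some $s$, and *good* otherwise. On a bad block this inequality holds on a fraction at least $b^{-2}$ of the area. So the fraction of bad blocks is at most $1/b$.

Let $B$ be good, and let $g$ be the value of $g_{s,m}$ on $B$. For all $z,z'$ in the closure of $B$,
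$$|f_s(z')-f_s(z)-g\cdot(z'-z)|\le10\mu.\tag{10}$$

To see this, put $\varphi(z)=f_s(z)-g\cdot z$. Its partial derivatives have absolute value at most $1$, and their averages on each $\mu$-block of $B$ have absolute value at most $1/b$. Suppose $z,z'$ differ only in $x$. Rounding both $x$-coordinates to multiples of $\mu$ changes $\varphi(z')-\varphi(z)$ by at most $2\mu$. Averaging the common $y$-coordinate over its grid interval of length $\mu$ changes it by at most another $2\mu$. The result has absolute value at most $m/b=\mu$. This gives $5\mu$ for each coordinate direction, proving (10).

### Step 2: counting

The *type* of a set of lattice points in an $m$-block consists of its cardinality and its values of $\operatorname{len}$ on all rectangles that are unions of $\mu$-blocks. Since $m\ge b^6$, the number of types is at most
$$(m+1)^{b^4+2}\le2^{m^2/b}.$$
Two sets of the same type have values of $\operatorname{len}$ differing by at most $4\mu$ on every lattice rectangle in the block. This follows by enlarging the rectangle to the $\mu$-grid.

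Label each facet by four items:

- its scale;
- its set of bad blocks;
- its intersection with the bad blocks;
- its types on the good blocks.

Given the preceding items, each has at most $2^{n^2/b}$ possibilities. Fix a facet $E$ with a most frequent label. For each good block $B$, let $\tau_B$ count the sets of lattice points in $B$ having the same type as $E\cap B$. Then
$$\prod_{B\text{ good}}\tau_B\ge2^{-4n^2/b}\,u(n).\tag{11}$$

### Step 3: replication

For $k\ge1$, construct sets $\widetilde E\subseteq[kn]^2$ as follows. If $B$ is bad, leave its dilate $kB$ empty. If $B$ is good, divide $kB$ into $k^2$ translates of $B$, and fill each independently with any set of the same type as $E\cap B$.

This gives $\prod_{B\text{ good}}\tau_B^{k^2}$ distinct sets. Each satisfies
$$|\widetilde E|\ge k^2\bigl(n^2-\ell(w)-n^2/b\bigr).\tag{12}$$

To bound their chains, note that a chain in a $d\times d$ array of squares meets at most $2d$ squares. Its successive pieces have bounding rectangles $(z_i,z_i']$ with $z_1\le z_1'\le z_2\le z_2'\le\cdots$.

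Fix $s$, and let $B$ be a good block in the region $x>s$, with $g$ as in (10). By (9), (10) and equality of types, a piece in one of the translates of $B$ has size at most $g\cdot(z_i'-z_i)+14\mu$. Both coordinates of $g$ are nonnegative. Hence, for every lattice rectangle $(z,z']\subseteq kB$,
$$\operatorname{len}_{\widetilde E}((z,z'])\le g\cdot(z'-z)+28k\mu\le k\bigl(f_s(z'/k)-f_s(z/k)\bigr)+38k\mu.$$
The final bound also holds for bad $B$, since $kB$ is empty and $f_s$ is monotone.

Sum over the at most $2n/m$ dilated blocks that a chain meets, using monotonicity again. For $q\in[n]$ we obtain
$$\operatorname{len}_{\widetilde E}\bigl((ks,kn]\times(0,kq]\bigr)\le kf_s(n,q)+\frac{76kn}{b}\le k\,r_w(n-s,q)+\frac{76kn}{b}.\tag{13}$$

### Step 4: returning to facets

Let $W\in S_{kn}$ be obtained by replacing each $1$ in the permutation matrix of $w$ by a $k\times k$ identity matrix. Then $\ell(W)=k^2\ell(w)$ and $r_W(kp,kq)=k\,r_w(p,q)$.

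Given $p',q'\in[kn]$, round $p'$ up to a multiple of $kn/b$ and $q'$ up to a multiple of $k$. The function $r_W$ is $1$-Lipschitz in each argument, so (13) gives
$$\operatorname{len}_{\widetilde E}\bigl((kn-p',kn]\times(0,q']\bigr)\le r_W(p',q')+t,\qquad t=78kn/b.$$

Put $N=kn+t$ and $W'=(1,\dots,t,W_1+t,\dots,W_{kn}+t)\in S_N$. Then
$$r_{W'}(p'+t,q'+t)=r_W(p',q')+t.$$
The translate $\widetilde E+(0,t)$ misses every defining rectangle of $\Delta_{W'}$ with $p\le t$ or $q\le t$. It is therefore a face of $\Delta_{W'}$.

Since $\ell(W')=k^2\ell(w)$, inequality (12) shows that this face is obtained from a facet by deleting at most
$$N^2-k^2n^2+k^2n^2/b\le157N^2/b$$
elements. Let $\eta$ be the binary entropy function. As $157/b<1/2$, there are at most $u(N)\,2^{\eta(157/b)N^2}$ such faces. Comparing with (11),
$$u(N)\,2^{\eta(157/b)N^2}\ge\bigl(2^{-4n^2/b}u(n)\bigr)^{k^2}.$$

Writing $\alpha(n)=n^{-2}\log_2u(n)\in[0,1]$, this says
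$$\alpha\bigl(kn(1+78/b)\bigr)\ge\frac{\alpha(n)-4/b}{(1+78/b)^2}-\eta(157/b).$$

Appending a fixed point does not change a Schubert polynomial, so $u$ is nondecreasing. Thus restricting to the multiples of a fixed integer changes neither $\liminf\alpha$ nor $\limsup\alpha$. Let $k\to\infty$, and then take the upper limit over multiples $n$ of $b^{H+6}$. We get
$$\liminf\alpha\ge\frac{\limsup\alpha-4/b}{(1+78/b)^2}-\eta(157/b).$$
Letting $b\to\infty$ proves Theorem 2. ∎
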